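\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathbb M}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\so}{\mathfrak{so}(3)}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\title{The Oseen--Frank energy as the limit of a head-to-tail symmetric spin system at fixed positive temperature}
\author{Claude}
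\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Lebwohl--Lasher model of nematics on the three-dimensional cubic lattice, at a fixed low temperature and with periodic boundary conditions, as the lattice spacing tends to zero along powers of two. We prove that the $Q$-tensor field satisfies a large deviation principle whose rate function is the one-constant Oseen--Frank energy, with a degree of orientation and an elastic constant that depend on the temperature. The result holds on the whole Sobolev space of line fields, including non-orientable fields and fields with point defects. The proof is an induction on length scales based on reflection positivity.
\end{abstract}

\section{Introduction}
In the passage from discrete to continuum theories one starts from point interactions on a lattice of spacing $\e$, identifies a macroscopic order parameter, and computes the energy that governs it as $\e\to0$. For unit vectors $u_x$ that cannot be distinguished from $-u_x$, Braides, Cicalese and Solombrino \cite{BCS} did this by $\Gamma$-convergence, with the tensor $Q=u\otimes u$ as order parameter. Their guiding example is the Lebwohl--Lasher model \cite{LL}, whose energy is the nearest-neighbor sum
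\begin{equation}\label{intro:energy}
E(Q)=\sum_{xy}\bigl(1-(u_x\cdot u_y)^2\bigr)=\frac12\sum_{xy}|Q_x-Q_y|^2 .
\end{equation}
In the plane they showed that $E$ converges to a Dirichlet integral on perfectly ordered tensors. For energies with oscillating ground states they also obtained Dirichlet integrals on tensors with a degree of orientation $s<1$.

Such limits describe zero temperature. In the physical model partial order is caused by thermal motion, and the Oseen--Frank energy is a \emph{free} energy whose coefficients depend on the temperature. It should therefore be derived from the Gibbs measure $e^{-\beta E}$ at fixed $\beta$. The difficulty is one of scale. In three dimensions the free energy of the sample is of order $\e^{-3}$, while an elastic deformation changes it only by order $\e^{-1}$. Moreover, the energy is not convex, the symmetry group is not abelian, and typical configurations contain a positive density of microscopic defects.

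Concerning earlier work at positive temperature, Oseen--Frank energies have been obtained from mean-field free energies by Liu and Wang \cite{LW} and by Taylor \cite{T}. Large deviation principles at volume order connect lattice Gibbs measures with nonlinear elasticity \cite{KL,CGR}. For \eqref{intro:energy}, long-range order was proved by Angelescu and Zagrebnov \cite{AZ} by the method of \cite{FSS}. For the related $O(N)$ models, Balaban's renormalization group gives the asymptotics of low-temperature correlations \cite{Ba,BO}. Giuliani and Ott \cite{GO} derived asymptotic expansions from infrared bounds and integration by parts, and asked whether reflection positivity could be used within a multiscale scheme. Garban and de Montgolfier \cite{GM} recently applied the regularity theory of lattice harmonic maps to Gibbs measures in boxes whose size is limited by the temperature. We know of no earlier derivation of the Oseen--Frank functional from a short-range model at fixed temperature.

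In the present paper we give such a derivation for \eqref{intro:energy} on the three-dimensional torus $\Om$. Theorem \ref{main} states that for every large $\beta$ there are constants $s$ and $\kappa$ such that, in the sense of large deviations,
$$
{\rm Prob}(Q_\e\approx Q)\approx\exp\Bigl(-\frac\beta\e\,\frac\kappa2\int_\Om|\nabla Q|^2dx\Bigr),\qquad Q=s\Bigl(n\otimes n-\frac13I\Bigr)+\frac13I .
$$
No regularity beyond $W^{1,2}$ and no topological restriction is imposed on $Q$.

The proof has three parts. In Section \ref{sec:scales} we observe that Gaussian domination is almost saturated for large $\beta$, so that block averages are almost Gaussian, uniformly in their size. This alone does not exclude other long-range degrees of freedom. We exclude them by two inductions on the scale, each of which alternates the Gaussian approximation with a self-improving inequality. The first inequality is the squaring of the purity defect of transfer operators, which comes from the recent proof of the Haldane gap (see \cite{Ta,Gr} for accounts and extensions). The second is a variant of disagreement percolation \cite{BM}.

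In Section \ref{sec:constants} we construct $s$ and $\kappa$ by a contraction argument, close in spirit to quantitative homogenization \cite{AKM}. In Section \ref{sec:proof} we prove the two large deviation bounds. A field with a point defect cannot be produced from a uniform state by rotations of finite Dirichlet energy. We therefore assemble the recovery measure from local pieces, using the idea of merging approximately Markov marginals \cite{KFM,Kim}.

\section{Notation and Preliminaries}
Let $\M$ be the space of symmetric $3\times3$ matrices, with the Frobenius product $A:B$. Let $\cN=\{u\otimes u:u\in S^2\}$ and let $K$ be its convex envelope. For $P\in\cN$ we set $P^s=sP+(1-s)I/3$, and $\cN_s=\{P^s:P\in\cN\}$. A rotation $g$ and a generator $X\in\so$ act by $g\cdot P=gPg^T$ and $X\cdot P=XP-PX$. Integrals over $\cN$ and $SO(3)$ refer to the invariant probability measures. Unless otherwise stated, $c,C$ are absolute positive constants and $\beta$ is large.

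We write $\pi_P$ for the orthogonal projection onto the tangent plane of $\cN$ at $P$. We fix $Q_*=e_3\otimes e_3$, with tangent plane $T$, projection $\pi$ and stabilizer $G_*\simeq O(2)$. Through $X\mapsto X\cdot Q_*$ we identify $T$ with the generators of rotations about axes orthogonal to $e_3$. Since $\cN$ is two-dimensional, for $\lambda\ge1$
\begin{equation}\label{orbit}
\int e^{-\lambda|g\cdot P-Q_*|^2}dg\le\frac C\lambda\quad(P\in\M),\qquad \int e^{-\lambda|g\cdot P-Q_*|^2}dg\ge\frac c\lambda\quad(P\in\cN).
\end{equation}
Let $\Pi$ be the nearest-point projection onto $\cN$, multiplied by a smooth cut-off function of $\dist(\cdot,\cN)$ equal to $1$ below $1/10$ and to $0$ above $1/5$. A matrix is orthogonal to the tangent plane at its projection, and so
\begin{equation}\label{Pi}
|\pi P-(\Pi P-Q_*)|\le C|P-Q_*|\,|\Pi P-Q_*|\qquad(P\in K).
\end{equation}

We work on discrete three-dimensional tori $\T$ whose sides are powers of two, at least $4$, and (except in trace formulas) within a factor $2$ of one another. Edges $xy$ are oriented along the axes, and lattice distances are in the sup norm. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $\ell^2$. For a cube $B$, we denote by $\ell_B$ its side, by $\lambda B$ the concentric cube of side $\lambda\ell_B$, and by $f_B$ the average of $f$ on $B$. A \emph{block} is a dyadic cube. For $Q:\T\to\cN$ we write $\omega_A=(Q_x)_{x\in A}$, and $\nabla Q(c)=\sum_{xy}c_{xy}(Q_y-Q_x)$ for a real edge function $c$. The cube $B$ is \emph{ordered} if $\dist(Q_B,\cN)\le1/10$. The words \emph{invariant} and \emph{equivariant} refer to simultaneous rotations of all spins.

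The Gibbs measure is
$$
\mu=Z^{-1}e^{-H}dQ,\qquad H=\frac\beta2\sum_{xy}|Q_x-Q_y|^2 .
$$
A subscript $R$ indicates the cubic torus of side $R$. We call $Y$ \emph{sub-Gaussian with variance $\sigma^2$} if $\E\exp(c|Y|^2/\sigma^2)\le2$, and we set $\|Y\|_{\exp}=\sup_{q\ge1}\|Y\|_{L^q}/q$. Distances between measures are in total variation.

\subsection{Gaussian domination and Ward identities}
Gaussian domination \cite{FSS} states that for every $\M$-valued edge function $c$
\begin{equation}\label{GD}
\mu\Bigl(\exp\Bigl(\sqrt\beta\sum_{xy}c_{xy}:(Q_y-Q_x)\Bigr)\Bigr)\le e^{\|c\|^2/2}.
\end{equation}
It remains true in a constant external field. In particular, if $\sum f_x=0$, then
\begin{equation}\label{GD2}
\sqrt\beta\sum_xf_xQ_x\ \text{ is sub-Gaussian with variance }\ \sum_{x,y}\frac{|f_x||f_y|}{1+|x-y|}.
\end{equation}
Thus $Q_B-Q_{B'}$ is sub-Gaussian with variance $C/(\beta r)$ for any two cubes of side at least $r\ge1$.

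For $\so$-valued functions $\theta$ on sites and $c$ on edges we define
$$
\partial_\theta G=\beta^{-1/2}\frac d{dt}G(e^{t\theta}\cdot Q)\Big|_{t=0},\qquad J(c)=\sqrt\beta\sum_{xy}(c_{xy}\cdot Q_x):Q_y .
$$
Then $\partial_\theta H=J(\nabla\theta)$, and integration by parts gives the Ward identity
\begin{equation}\label{Ward}
\mu\bigl(J(\nabla\theta)\,G\bigr)=\mu(\partial_\theta G).
\end{equation}

\begin{lemma}\label{basic}
{\rm(a)} The probability that $n$ given disjoint cubes of side $r$ all fail to be ordered is at most $e^{-c\beta rn}$.

{\rm(b)} For a tiling by $n$ cubes of side $r$, summing over adjacent pairs,
$$\mu\Bigl(\exp\Bigl(c\beta r\sum_{B\sim B'}|Q_B-Q_{B'}|^2\Bigr)\Bigr)\le e^{Cn}.$$

{\rm(c)} $J(c)$ is sub-Gaussian with variance $C\|c\|^2$.
\end{lemma}
\begin{proof}
Integrating \eqref{GD} against a Gaussian measure shows that, for a quadratic form $0\le\mathcal Q\le\frac14\|\nabla\cdot\|^2$, the mean of $e^{\beta\mathcal Q(Q)}$ is at most that of $e^{\mathcal Q}$ for the Gaussian free field. The latter is at most $e^{2\E\mathcal Q}$. Apply this to $cr^{-2}\sum_B\sum_{x\in B}|Q_x-Q_B|^2$ and to $cr\sum|Q_B-Q_{B'}|^2$, whose free-field means are at most $Crn$ and $Cn$. The first form is at least $c'rn$ on the event in (a). This proves (a) and (b).

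For (c) we may assume that all $c_{xy}$ generate rotations about one axis. Write $Q_x=u_x\otimes u_x$ with nonnegative axial component of $u_x$. Then $e^{\beta(u_x\cdot u_y)^2}$ has nonnegative Fourier coefficients in the difference of the azimuths. Hence $Z$ does not increase if $Q_y$ is replaced by $e^{\pm c_{xy}/\sqrt\beta}\cdot Q_y$ in each term of $H$. This replacement changes $H$ by $\pm J(c)+O(\|c\|^2)$.
\end{proof}

\subsection{Pinnings, observations and reflections}
For a block $B$ set $y_B=\sqrt{\beta\ell_B}\,(\Pi Q_B-Q_*)$. A \emph{pinning} is a sum $\cP=\frac12\sum_Bt_B|y_B|^2$ with $0\le t_B\le1$. We write $\mu^\cP$ for the Gibbs measure of $H+\cP$. The \emph{homogeneous pinning} at scale $\tau\ge1$ has
$$
t_B=t_B(\tau)=\bigl(1-|\log_2(\tau/\ell_B)|\bigr)_+ .
$$
Its Gibbs measure and partition function are $\mu^\tau$ and $Z^\tau$. It involves only blocks of sides $\ell(\tau)$ and $\ell(\tau)/2$, where $\ell(\tau)$ is the least power of two not smaller than $\tau$.

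The \emph{observation} of $B$ is a random point $\psi_B\in\cN$. Given the spins, the observations are independent, with densities
$$
\varphi_B(\psi)\propto\exp\bigl(-\tfrac12\beta\ell_B|\Pi Q_B-\psi|^2\bigr),\qquad \varphi_B\le C\beta\ell_B .
$$
We denote by $\psi^\ell_V$ the observations of the blocks of side $\ell$ contained in $V$.

We recall the standard consequences of reflection positivity \cite{FILS,Bi}. Let $\nu$ be $\mu$ or $\mu^\tau$. Tile the torus of side $R\ge2r$ by $n$ cubes of side $r$, which in the second case are unions of blocks of side $\ell(\tau)$. For a function $G\ge0$ of the spins in one cube, let $G^\sharp$ be the product of its $n$ images under reflections in the faces of the tiling, and let $[G]_R=\nu_R(G^\sharp)^{1/n}$. Then $[\,\cdot\,]_R$ is subadditive, and for functions on distinct cubes the chessboard estimate holds:
\begin{equation}\label{chess}
\nu_R\Bigl(\prod_jG_j\Bigr)\le\prod_j[G_j]_R .
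\end{equation}
Let $Z$ be the partition function of $\nu$. As a function of one side $2rj$ of the torus, $Z\nu(G^\sharp)$ equals $\tr\mathsf T^j$ for a nonnegative operator $\mathsf T$. Hence
\begin{equation}\label{trace}
Z_R\,\nu_R(G^\sharp)\le\bigl(Z_{2r}\,\nu_{2r}(G^\sharp)\bigr)^{n/8}.
\end{equation}

Finally, for random variables $A,A',B$ we measure conditional dependence by
$$
\cI(A;A'|B)=\E\,\bigl\|{\rm Law}(A|A',B)-{\rm Law}(A|B)\bigr\|_{TV}.
$$
This quantity is symmetric and monotone in $A,A'$, and is a Lipschitz function of the joint law. By the triangle inequality, for any variable $Y$ and any kernel $k$,
\begin{gather}
\cI(A;A'|B)\le\cI(A,Y;A'|B)\le\cI(Y;A'|B)+\cI(A;A'|B,Y),\label{chain}\\
\cI(A;A'|B)\le2\,\E\,\|{\rm Law}(A|A',B)-k(B)\|_{TV}.\label{kernel}
\end{gather}

\section{The energy model: the gradient-type scaling at positive temperature}
Let $\Om=\R^3/\Z^3$ and $\e=1/L$, with $L$ a power of two. We identify a configuration on the torus of side $L$ with its piecewise-constant interpolation $Q_\e$ on $\Om$. It belongs to $\mathcal X=L^\infty(\Om;K)$, which is compact and metrizable in the weak$^*$ topology.

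\begin{theorem}\label{main}
There is $\beta_0$ such that for every $\beta\ge\beta_0$ there exist $s\in(0,1]$ and $\kappa>0$, both equal to $1+O(\beta^{-1/2})$, with the following property. Define
$$
F(Q)=\begin{cases}\displaystyle\frac\kappa2\int_\Om|\nabla Q|^2dx&\text{if }Q\in W^{1,2}(\Om;\cN_s),\\ +\infty&\text{otherwise.}\end{cases}
$$
\begin{itemize}
\item[\rm(i)] {\rm Lower bound for the free energy.} For every closed $\mathcal C\subset\mathcal X$,
$$\liminf_{\e\to0}\Bigl(-\frac\e\beta\log\mu_L(Q_\e\in\mathcal C)\Bigr)\ge\inf_{\mathcal C}F.$$
\item[\rm(ii)] {\rm Upper bound for the free energy.} For every open $\mathcal O\subset\mathcal X$,
$$\limsup_{\e\to0}\Bigl(-\frac\e\beta\log\mu_L(Q_\e\in\mathcal O)\Bigr)\le\inf_{\mathcal O}F.$$
\end{itemize}
\end{theorem}

\begin{remark}
Where $Q=(n\otimes n)^s$, the energy density is $\kappa s^2|\nabla n|^2$. Thus $F$ is the Oseen--Frank energy with Frank constant $2\kappa s^2$. Let $\Phi$ be continuous on $\mathcal X$, for instance the energy $-\int_\Om h:Q\,dx$ of an applied field $h\in L^1(\Om;\M)$. By Varadhan's lemma,
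$$
-\frac\e\beta\log\mu_L\bigl(e^{-\beta\Phi(Q_\e)/\e}\bigr)\to\min(F+\Phi),
$$
and the corresponding Gibbs measures concentrate on the minimizers of $F+\Phi$.
\end{remark}

\begin{remark}
Smooth maps are not dense in $W^{1,2}(\Om;\cN_s)$. Relaxing the Dirichlet integral from smooth maps adds a line energy joining the point defects, as in \cite{BBC}. Theorem \ref{main} shows that the lattice model pays no such cost. We do not treat boundary anchoring, or the larger scaling $\e^{-1}|\log\e|$ of disclination lines.
\end{remark}

\section{Estimates uniform in the length scale}\label{sec:scales}
In this section and in Lemma \ref{contraction}, $o(1)$ denotes a quantity that tends to zero as $\beta\to\infty$, \emph{uniformly in the length scale}, when all ratios of lengths are fixed.

\subsection{Gaussian approximation}
\begin{lemma}\label{density}
Let $\cP$ involve $n$ blocks, of sides $\ell$ or $\ell/2$, with $t_{B_0}\ge1/2$ for one of them. Then, for every invariant $G\ge0$,
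$$
e^{-Cn}\le\beta\ell\,\mu(e^{-\cP})\le C,\qquad \mu^\cP\bigl(G\,e^{|y_{B_0}|^2/8}\bigr)\le e^{Cn}\mu(G).
$$
\end{lemma}
\begin{proof}
Averaging over rotations and using \eqref{orbit} gives $\beta\ell\,\mu(Ge^{-|y_{B_0}|^2/8})\le C\mu(G)$. On an invariant event of probability at least $1/2$, the block $B_0$ is ordered and $\beta\ell\sum_B|\Pi Q_B-\Pi Q_{B_0}|^2\le Cn$. There $\cP\le Cn(1+|y_{B_0}|^2)$, and \eqref{orbit} gives the lower bound. These two estimates imply the lemma.
\end{proof}

Conditioning on $\psi_{B_0}=Q_*$ does not change the law of invariant functions. On the event that $B_0$ is ordered, the conditioned measure is proportional to the measure pinned at $B_0$ alone, with $t_{B_0}=1$. These two measures therefore differ by $o(1)$.

Set $\phi=\sqrt\beta\,\pi Q$ and $\hat\psi_B=\sqrt{\beta\ell_B}\,\pi\psi_B$. In the \emph{Gaussian model} associated with $\cP$, by contrast, $\phi$ is the centered $T$-valued Gaussian field with inverse covariance
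$$
\cL=-\Delta+\mathsf M,\qquad\langle f,\mathsf Mf\rangle=\sum_Bt_B\ell_B|f_B|^2,
$$
and $\hat\psi_B$ is $\sqrt{\ell_B}\,\phi_B$ plus an independent standard Gaussian vector.

\begin{proposition}\label{gauss}
Fix $n$. Consider a torus with sides in $[\ell,n\ell]$ and all its blocks of side at least $\ell/n$. Let $\cP$ be homogeneous with $\ell(\tau)=\ell$, or the pinning of one block of side $\ell$. Let $D$ be any set of sites, and let $h$ solve $\cL h=0$ in $D$, $h=\phi$ outside $D$. Under $\mu^\cP$, uniformly in $D$:
\begin{itemize}
\item[\rm(a)] the law of $(\hat\psi_B)_B$ given $\omega_{D^c}$ is at mean distance $o(1)$ from its law in the Gaussian model given the values $\phi|_{D^c}$;
\item[\rm(b)] the characteristic function of $(\sqrt{\ell_B}\,h_B)_B$ is that of the Gaussian model, up to $o(1)$;
\item[\rm(c)] the mean of $|y_B|^2$ is the Gaussian mean of $\ell_B|\phi_B|^2$, up to $o(1)$.
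\end{itemize}
\end{proposition}
\begin{proof}
Constants may depend on $n$. By \eqref{GD2} and Lemmas \ref{basic} and \ref{density}, the variables $y_B$ and $\sqrt\beta(Q_x-Q_*)$ have bounded moments of all orders. So do $J(c)$ and $\sqrt\beta\nabla Q(c)$ for $\|c\|\le1$. By \eqref{Pi}, $y_B=\sqrt{\ell_B}\,\phi_B+o(1)$ in every $L^q$.

\emph{Step 1.} We show that, for real $\theta$ with $\|\nabla\theta\|\le1$ and for $|X|\le1$,
\begin{equation}\label{score}
J-\zeta=o(1)\ \text{in probability},\quad J=J(\nabla\theta\,X),\quad\zeta=\sqrt\beta\,(X\cdot Q_*):\nabla Q(\nabla\theta).
\end{equation}
We first use the translation-invariant measure $\tilde\mu\propto\exp(\beta^{1/4}Q_\T:Q_*)\,\mu$. Up to a constant, the rotation average of this weight lies between $\exp(\pm\beta^{1/4}|Q_\T-Q_0|)$. By \eqref{GD2}, invariant functions have the same law under $\tilde\mu$ and $\mu$ up to $o(1)$. Laplace's method on each orbit then gives $Q_0=Q_*+o(1)$ in $\tilde\mu$-probability.

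We may take $\theta_\T=0$, so that $|\theta|_\T\le C$. Then \eqref{Ward} holds for $\tilde\mu$ with an error at most $C\beta^{-1/4}\tilde\mu(|G|)$. With $a=|X\cdot Q_*|^2\|\nabla\theta\|^2$ we obtain
\begin{align*}
\tilde\mu(J^2)&=\sum_{xy}(\theta_y-\theta_x)^2\,\tilde\mu\bigl((X\cdot Q_x):(X\cdot Q_y)\bigr)+o(1)=a+o(1),\\
\tilde\mu(J\zeta)&=\|\nabla\theta\|^2\,\tilde\mu\bigl((X\cdot Q_*):(X\cdot Q_0)\bigr)+o(1)=a+o(1),
\end{align*}
while $\tilde\mu(\zeta^2)\le a$ by \eqref{GD}. This proves \eqref{score} for $\tilde\mu$. If we replace $Q_*$ by $Q_0$ and take the maximum over $X$, the error becomes an invariant function. The estimate therefore passes to $\mu$, and then to $\mu^\cP$.

\emph{Step 2.} For bounded $\lambda_B\in T$ define $f$ by $\langle f,\phi\rangle=\sum\sqrt{\ell_B}\,\lambda_B:\phi_B$. Let $\theta$ solve $\cL\theta=f$ in $D$ and vanish outside $D$. By the Poincar\'e inequality $\cL\ge c\ell^{-2}$. Since $\|f\|\le C/\ell$, we get $\|\theta\|\le C\ell$ and $\|\nabla\theta\|\le C$. Put $Y=\langle f,\phi-h\rangle=\langle\theta,\cL\phi\rangle$. By Step 1 and $D\Pi(Q_*)=\pi$, we have in $L^1$
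$$
\partial_\theta(H+\cP)=Y+o(1),\qquad\partial_\theta Y=\sum_xf_x:(\theta_x\cdot Q_x)=\langle f,\theta\rangle+o(1).
$$
Let $G$ be a function of $\omega_{D^c}$ with $|G|\le1$. Integration by parts shows that $u(t)=\mu^\cP(Ge^{itY})$ satisfies $u'=-t\langle f,\theta\rangle u+o(1)$, uniformly in $G$. Hence
$$
\E[e^{iY}|\omega_{D^c}]=e^{-\langle f,\theta\rangle/2}+o(1)\quad\text{in }L^1 .
$$
The case $D=\T$ gives (c), and comparing it with a general $D$ gives (b).

Given the spins, $\hat\psi_B$ is at mean distance $o(1)$ from $\sqrt{\ell_B}\,\phi_B$ plus a standard Gaussian. After this convolution the conditional characteristic functions have a common integrable bound. By Fourier inversion the conditional densities are uniformly close in mean, which gives (a).
\end{proof}

We will use one deterministic estimate. Suppose that the blocks in $\mathsf M$ have sides $\ell$ or $\ell/2$. From the identity $\langle\chi v,\cL\chi v\rangle-\langle\chi^2v,\cL v\rangle=-\frac12\sum\cL_{xy}(\chi_x-\chi_y)^2v_x:v_y$ we get
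\begin{equation}\label{IMS}
\langle\chi v,\cL\chi v\rangle\le\langle\chi^2v,\cL v\rangle+C\sum_{\ell_B=\ell}{\rm Lip}(\chi;3B)^2\sum_{x\in B}|v_x|^2 .
\end{equation}
For a homogeneous pinning $\cL\ge c\ell^{-2}$, with $c$ absolute. Exponential weights $\chi$ then give $\|1_B\cL^{-1}1_{B'}\|\le C\ell^2e^{-c\,\dist(B,B')/\ell}$ on $\Z^3$. By the method of images, the Gaussian mean of $\ell_B|\phi_B|^2$ on a torus with sides at least $m\ell$ is within $Ce^{-cm}$ of its value on $\Z^3$.

\subsection{Finite-size corrections and product bounds}
\begin{proposition}\label{finite}
There is a power of two $m_0$ such that, for all large $\beta$ and all $\tau\ge1$, some $p_\tau\in\R$ satisfies
$$
p_\tau R^3\le\log Z^\tau_R\le p_\tau R^3+1\qquad\text{for }R\ge m_0\ell(\tau).
$$
\end{proposition}
\begin{proof}
Let $\eta_\tau(R)$ be the oscillation over $\{R,2R\}^3$ of
$$g(R_1,R_2,R_3)=\frac{R^3}{R_1R_2R_3}\log Z^\tau(R_1,R_2,R_3).$$
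We claim that
\begin{equation}\label{square}
\eta_\tau(R)\le1\quad\Longrightarrow\quad\eta_\tau(2R)\le C\eta_\tau(R)^2 .
\end{equation}
Let $f(j)=\log\tr\mathsf T^j$ with $\mathsf T\ge0$. Normalize the largest eigenvalue to $1$ and write $\tr\mathsf T=1+x$. Then
$$2f(1)-f(2)\ge\log(1+x),\qquad0\le2f(2)-f(4)\le2x^2 .$$
So, if $g$ changes by $\eta\le C$ when one side passes from $R$ to $2R$, it changes by $O(\eta^2)$ when that side passes from $2R$ to $4R$. Applying this in the three directions in turn, we find that the oscillation of $g$ on $\{R,2R,4R\}^3$ is at most $C\eta_\tau(R)$. Applying it again gives \eqref{square}.

Fix $\eta_0\le1/2$ with $C\eta_0\le1/2$. We prove by induction on $\ell=\ell(\tau)$ that $\eta_\tau(m_0\ell)\le\eta_0$. For $\tau=1$, Laplace's method shows that $\log Z^1$ is a multiple of the volume minus $\log\det(-\Delta+1)$, up to $o(1)$. Thus $\eta_1(m_0)\le Cm_0^3e^{-cm_0}+o(1)$.

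For $\ell/2<\tau\le\ell$, the inductive hypothesis and \eqref{square} give $\eta_{\ell/2}(m_0\ell)\le\eta_0/2$. Moreover
\begin{equation}\label{dlogZ}
\frac d{d\tau}\log Z^\tau=-\frac12\sum_Bt_B'(\tau)\,\mu^\tau(|y_B|^2).
\end{equation}
By Proposition \ref{gauss}(c) and the remark following \eqref{IMS},
$$\eta_\tau(m_0\ell)\le\eta_0/2+Cm_0^3e^{-cm_0}+o(1).$$
The induction closes if we choose $m_0$ and then $\beta$ large. Finally, $R^{-3}\log Z_R^\tau$ decreases to a limit $p_\tau$ by \eqref{trace}, and $\log Z^\tau_R-p_\tau R^3\le\sum_{j\ge0}8^{-j}\eta_\tau(2^jR)\le1$.
\end{proof}

\begin{proposition}\label{product}
Let $0\le G\le1$ depend on the spins in a cube of side $r$. Let $R\ge2r$ and $\zeta=[G]_{2r}$, so that $\zeta\le\nu_{2r}(G)^{1/8}$.
\begin{itemize}
\item[\rm(a)] For $\nu=\mu^\tau$ and $2r\ge m_0\ell(\tau)$, we have $[G]_R\le2\zeta$.
\item[\rm(b)] For $\nu=\mu$, $2r\ge m_0$ and $G$ invariant, we have $[G]_R\le C\zeta\log(2/\zeta)$.
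\item[\rm(c)] Let $2r\ge m_0$. Let $F_1,\dots,F_j$ be invariant functions on distinct cubes of the tiling, with $\|F_i\|_{\exp}\le1$ under $\mu_{2r}$. Then $\mu_R(\exp(c\sum|F_i|))\le C^j$.
\end{itemize}
\end{proposition}
\begin{proof}
Part (a) follows from \eqref{trace} and Proposition \ref{finite}. For (b) take $p=p_\tau$ with $\tau=2r/m_0$. By Lemma \ref{density} and Proposition \ref{finite},
$$
Z_{2r}\le C\beta r\,e^{8pr^3},\qquad Z_R\ge c\beta r\,e^{pR^3}.
$$
We may assume that the $n$ cubes are blocks. Let $\mathcal A$ be the event that their observations satisfy $\beta r\sum_{B\sim B'}|\psi_B-\psi_{B'}|^2\le An$, where $A\ge1$. The conditional mean of $\exp(c\beta r|\psi_B-\Pi Q_B|^2)$ is at most $C$ if $B$ is ordered, and at most $e^{4c\beta r}$ otherwise. By Lemma \ref{basic}(a),(b), $\mathcal A^c$ thus has probability at most $e^{(C-cA)n}$. Integrating along a spanning tree, we see that the volume of $\mathcal A$ in $\cN^n$ is at most $e^n(CA/\beta r)^{n-1}$.

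For fixed $(\psi_B)$, apply \eqref{chess} and \eqref{trace} to the functions $G\varphi_B(\psi_B)$. On the torus of side $2r$, bound seven of the eight densities by $C\beta r$. By invariance, the eighth does not change the mean of $G^\sharp$. Each cube therefore contributes at most
$$(Z_{2r}(C\beta r)^7\zeta^8)^{1/8}\le C\beta r\,e^{pr^3}\zeta .$$
Integrating over $\mathcal A$ and dividing by $Z_R$ gives $\mu_R(G^\sharp)\le(CA\zeta)^n+e^{(C-cA)n}$. The choice $A=C'\log(2/\zeta)$ proves (b).

By (b), the indicator of $\{|F_i|\ge k\}$ satisfies $[\,\cdot\,]_R\le Ce^{-ck}$. Subadditivity and \eqref{chess} give (c).
\end{proof}

\subsection{Decay of conditional dependence}
We tile a torus by equal cubes, called \emph{cells}, and measure distances between cells in units of their side. We consider Gibbs measures whose interactions couple only equal or adjacent cells. They may be accompanied by observations $\psi$ of blocks contained in cells.

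\begin{lemma}\label{perc}
There are absolute constants $\eta,\epsilon>0$ with the following property. For each cell $z$ and each union of cells $S\subset3z\setminus z$, let a kernel $k_{z,S}(\omega_S,\psi_{3z})$ be given. Call $z$ \emph{bad} if, for some $S$, the law of $\omega_z$ given $(\omega_{S\cup(3z)^c},\psi_{3z})$ is at distance more than $\eta$ from this kernel. Suppose that any $j$ cells are all bad with probability at most $2\epsilon^j$. Then
\begin{equation}\label{mixing}
\cI(\omega_z;\omega_{V^c}\,|\,\omega_S,\psi_V)\le Ce^{-cn}
\end{equation}
whenever $S\subset V$ are unions of cells and $V$ contains all cells within distance $n$ of $z$.
\end{lemma}
\begin{proof}
Take two copies of the system with the same $(\omega_S,\psi_V)$ and with conditionally independent values in $z$. Declare $z$ infected. We reveal further cells, sampling each copy from its law given $\psi_V$ and its own revealed cells. Revealed cells that are not infected will agree in the two copies.

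Choose an unrevealed cell $z'$ at distance exactly $2$ from the infected set. Let $q$ be the sum, over the two copies, of the conditional probabilities that $z'$ is bad. There are two cases.
\begin{itemize}
\item If $q\le\eta$, the two conditional laws of $\omega_{z'}$ are within $3\eta$, because the revealed cells in $3z'$ agree. We couple them optimally, and infect $z'$ if the values differ.
\item If $q>\eta$, we reveal and infect all cells within distance $2$ of $z'$. This determines whether $z'$ is bad. It is bad in some copy with conditional probability at least $\eta/2$.
\end{itemize}
We stop when the infected set comes within distance $5$ of $V^c$, or when no $z'$ is left. In the second case a layer of agreeing cells separates the infected set from $V^c$, and by the Markov property the copies can be made equal on $V^c$. The left-hand side of \eqref{mixing} is therefore at most the probability of $j=\lfloor n/10\rfloor$ infections, for $n\ge20$.

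The first $j$ infections occur within $Cj$ steps. The probability that half of them are of the first kind is at most $2^{Cj}(3\eta)^{j/2}$, which is at most $e^{-j}$ for small $\eta$. If half are of the second kind, then, except with probability $e^{-c\eta j}$, one copy has at least $\eta j/16$ bad infected cells. The infected set has at most $Cj$ cells, contains $z$, and is connected by steps of length at most $2$. There are at most $C^j$ choices for such a set and a subset of it. This case has probability at most $C^j\epsilon^{\eta j/16}$, and we choose $\epsilon$ small.
\end{proof}

\begin{proposition}\label{mix}
There is a power of two $m\ge m_0$ such that, for all large $\beta$ and all powers of two $\ell$, estimate \eqref{mixing} holds for the dyadic cells of side $m\ell$ on every cubic torus of side at least $16m\ell$, in both of the following cases:

{\rm(a)} the measure $\mu$, with the observations $\psi=\psi^\ell$;

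{\rm(b)} the measure $\mu^\tau$ with $\ell(\tau)=\ell$, without observations.
\end{proposition}
\begin{proof}
Write $U=3z$. It suffices to prove that, on the torus of side $16m\ell$,
\begin{equation}\label{criterion}
\cI(\omega_z;\omega_{U^c}\,|\,\omega_S,\psi_U)\le\delta_0\qquad\text{for all }S\subset U\setminus z,
\end{equation}
with a small absolute constant $\delta_0$. Indeed, let $k_{z,S}$ be the law of $\omega_z$ given $(\omega_S,\psi_U)$ on that torus. The probability that $z$ is bad, given the spins, depends only on $\omega_{5z}$ and is the same function on all larger tori. It is invariant in case (a), and its mean on the small torus is at most $C\delta_0/\eta$. Among $j$ cells, at least $j/8^3$ are congruent modulo $8$. So \eqref{chess} and Proposition \ref{product}, with $r=8m\ell$, give the hypothesis of Lemma \ref{perc}.

We prove \eqref{criterion} by induction on $\ell$. We will choose $m$, then a power of two $\Theta$, then $\beta$. Let $V=2z$. Set $\psi'=\psi^{\ell/\Theta}_V$ if $\ell\ge\Theta$, and $\psi'=\omega_V$ otherwise. By \eqref{chain}, the left-hand side of \eqref{criterion} is at most $\cI_1+\cI_2$, where
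$$
\cI_1=\cI(\psi';\omega_{U^c}|\omega_S,\psi_U),\qquad\cI_2=\cI(\omega_z;\omega_{V^c}|\omega_S,\psi_U,\psi').
$$

\emph{Step 1: $\cI_1\le Cm^3e^{-cm}+o(1)$.} In case (a), by invariance, we may fix one observation in $U$ to be $Q_*$, and then replace it by a pinning. Let $D=U\setminus S$. By Proposition \ref{gauss}(a) we may replace the law of $(\psi',\psi_U)$ given $\omega_{D^c}$ by the Gaussian one. If $\ell<\Theta$ the torus has bounded size, and this follows instead from Laplace's method.

In the Gaussian model, given $\phi|_{D^c}$ and $\psi_U$, the inverse covariance in $D$ is an operator $\cL=-\Delta+\mathsf M$ in which $\mathsf M$ is homogeneous throughout $U$. As the kernel in \eqref{kernel} we take the one obtained by setting $\phi=0$ on $U^c$. This shifts the conditional mean by the solution of
$$\cL v=0\ \text{ in }D,\qquad v=0\ \text{ on }S,\qquad v=\phi\ \text{ on }U^c .$$

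Let $v_0$ be the harmonic function with the same boundary values. Then $v_0(x)=\sum_yw_y\phi_y$, where $w\ge0$ is dominated by the harmonic measure of $U$ seen from $x$. The Green function is superharmonic, so the double sum in \eqref{GD2} for $w$ is at most $C/\dist(x,U^c)$. Subtract the average over a pinned block $B_0$ with $t_{B_0}\ge1/2$, and use \eqref{GD2}, Lemma \ref{density} and Jensen's inequality. This gives
$$
\E|v_0(x)|^2\le Cm^3\bigl(\ell^{-1}+\dist(x,U^c)^{-1}\bigr).
$$
By Minkowski's inequality, the averages of $v_0$ on blocks of side $\ell$ or $\ell/2$ have mean square at most $Cm^3/\ell$. We have $\cL(v-v_0)=-\mathsf Mv_0$ in $D$, and $\cL\ge c\ell^{-2}$ there. Hence $\E\sum_{U'}|v|^2\le Cm^6\ell^2$, where $U'=\{\dist(\cdot,U^c)\ge\ell\}$.

Apply \eqref{IMS} with $\chi$ proportional to $(e^{-c\,\dist(\cdot,V)/\ell}-e^{-cm/4})_+$ and equal to $1$ on $V$. For small $c$ the part of the error proportional to $\|\chi v\|^2$ is absorbed by the left-hand side. We get $\E\langle\chi v,\cL\chi v\rangle\le Cm^6e^{-cm/2}$. Shifting the field by $\chi v$ changes its law by at most $\langle\chi v,\cL\chi v\rangle^{1/2}$, and $\chi v=v$ on $V$. This proves Step 1, with $C$ and $c$ independent of $\Theta$. We fix $m$ so that $Cm^3e^{-cm}\le\delta_0/2$.

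\emph{Step 2: $\cI_2$ is small.} If $\ell<\Theta$, then $\cI_2=0$. Otherwise let $k$ be the $\mu$-law of $\omega_V$ given $(\omega_{S\cup V^c},\psi')$. Apply case (a) at scale $\ell/\Theta$, and \eqref{chain}, to the $\Theta^3$ small cells in $z$. It follows that the marginal of $k$ on $z$ is at $\mu$-mean distance at most $C\Theta^3e^{-c\Theta}$ from an equivariant kernel depending only on $(\omega_{S\cap V},\psi')$.

The conditional law that occurs in $\cI_2$ is $k$ reweighted by the densities $\varphi_B(\psi_B)$ in case (a), or by the pinning in case (b). These weights involve blocks $B\subset V$ of side $\ell$ or $\ell/2$. Let $\bar\psi_B$ be the average of the observations $\psi'$ inside $B$. Let $\mathcal G$ be the event that all these blocks are ordered and satisfy
$$\sqrt{\beta\ell}\,|\Pi Q_B-\bar\psi_B|\le\Theta^{-1/2}.$$
The observation noise contributes a variance $C\Theta^{-2}$ to the left-hand side, and the nonlinearity of $\Pi$ contributes $o(1)$. Hence $\mu(\mathcal G^c)\le Cm^3/\Theta+o(1)$.

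These estimates concern invariant quantities. By Lemma \ref{density} they hold also under $\mu^\tau$, up to a factor depending on $m$. In particular $\mathcal G^c$ has small mean probability under both $k$ and its reweighted version. On $\mathcal G$, replacing $\Pi Q_B$ by $\bar\psi_B$ makes the weight a function of the conditioning variables. This changes the logarithm of the weight by at most $\Theta^{-1/2}$ times a function of those variables which is tight, uniformly in $\Theta$. The two conditional laws are therefore close in mean. By \eqref{kernel}, $\cI_2$ is as small as we wish if $\Theta$, and then $\beta$, are large.
\end{proof}

We fix $\delta_0$ with some room to spare. We require that in case (b) the bound for $j$ bad cells be $\epsilon^{2j}$, even if $\eta$ is replaced by $\eta/2$ and each bad event is enlarged by an event in $5z$ of probability at most $\delta_0$ on the small torus. From now on $m$ is an absolute constant.

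\section{The degree of orientation and the elastic constant}\label{sec:constants}
For a block $b$ of side $r$, let $\E_b$ be the conditional expectation under $\mu$ given the spins outside $2b$. Let $c^{b,i}_{xy}=\frac12(1_b(x)+1_b(y))$ on edges of direction $i$, and $c^{b,i}_{xy}=0$ on the others. Set
$$
\xi_{b,i}=\sqrt\beta\,r^{-3/2}\,\nabla Q(c^{b,i}),\qquad\xi_b=(\xi_{b,1},\xi_{b,2},\xi_{b,3}).
$$
These variables are sub-Gaussian with bounded variance. If $B$ has side $\Lambda r$, then $\xi_B=\Lambda^{-3/2}\sum_{b\subset B}\xi_b$.

Let $W$ be $\M$ or $\so^*$. An \emph{observable of scale $r$} is an equivariant $W$-valued function $F_b$ of $\omega_{4b}$, defined for all $b$ by translation. We write $\|F\|_{(r)}$ for its norm $\|\cdot\|_{\exp}$ under $\mu_{8r}$. By Proposition \ref{product}(c), it controls the same norm on all larger tori. An affine $G_*$-equivariant map $a:T^3\to W$ is extended to the range of $\Pi$ by
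$$a[\lambda\,g\cdot Q_*](\xi)=\lambda\,g\cdot a(\pi(g^{-1}\cdot\xi)),\qquad0\le\lambda\le1 .$$

\begin{lemma}\label{contraction}
For every sufficiently large power of two $\Lambda$ there is a power of two $r_0$ such that the following holds for all large $\beta$ and all $r\ge r_0$. If $\|F\|_{(r)}\le1$, there is an affine $G_*$-equivariant map $a$, with coefficients bounded by an absolute constant, such that
$$
Y_B=\Lambda^{-3/2}\,\E_B\sum_{b\subset B}\bigl(F_b-a[\Pi Q_B](\xi_b)\bigr)\quad\text{satisfies}\quad\|Y\|_{(\Lambda r)}\le\frac14 .
$$
If $F_b$ is even or odd under a reflection of $b$, so is $a(\pi\xi_b)$.
\end{lemma}
\begin{proof}
We work on the torus of side $8\Lambda r$.

\emph{Step 1: high moments.} Split the cubes $4b$ into $64$ classes, each contained in a tiling. For any $a$ with bounded coefficients, Proposition \ref{product}(c), \eqref{GD} and the inequalities of H\"older and Jensen give $\mu(\exp(c\Lambda^{3/2}|Y|))\le e^{C\Lambda^3}$. Hence
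$$\|Y\|_{L^q}\le C\Lambda^{3/2}+Cq\Lambda^{-3/2}.$$
This is at most $q/4$ for $q\ge q_0=C'\Lambda^{3/2}$. For $q\le q_0$ the same bound gives uniform integrability. It therefore suffices to approximate $|Y|$ in law, as closely as we wish, by a variable whose $L^q$ norms are at most $q/8$ for $q\le q_0$.

\emph{Step 2: reduction to the Gaussian model.} Let $\ell=r/N$, where $N=r_0$ is a large power of two, and let $\rho$ be a large number. We call an error \emph{small} if it tends to zero in probability when $\beta$, then $\rho$, then $N$ tend to infinity, uniformly in $r$ and $F$.

Set $f_b=\E[F_b|\psi^\ell_{8b}]$. By Proposition \ref{mix}(a) and \eqref{chain}, additional conditioning on the spins outside $8b$ changes $f_b$ by at most $(CN^3e^{-cN})^{1/2}$ in $L^1$. Thus $\E_BF_b-\E_Bf_b$ is small. We now pin one block of side $\ell$ outside $2B$. This leaves $\E_B$ unchanged, changes the law of $|Y|$ by $o(1)$, and makes $\Pi Q_B-Q_*$ small.

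Regard $f_b$ as a function $f$ of the coordinates $\hat\psi$. On bounded sets it is bounded and Lipschitz, uniformly in $\beta,r,F$. Indeed, by \eqref{GD2}, conditioning on bounded values $\hat\psi$ gives a measure with bounded density with respect to conditioning on just one of them. The derivatives of $f$ are covariances of $F_b$ with variables bounded by $C(|\hat\psi_{b'}|+|y_{b'}|)$, where $b'$ runs over the observed blocks.

A rotation by an angle of order $(\beta\ell)^{-1/2}$ translates all the $\hat\psi$ by a common vector, up to $o(1)$. Let $\tilde\psi$ be $\hat\psi$ minus its average over the blocks in $8b$. By equivariance and the Lipschitz bound, $f_b$ differs by a small error from
$$f_b^0=f(\tilde\psi)\,1_{\{|\tilde\psi|\le\rho\}}.$$
In the Gaussian model, the $L^2$ norm of $f_b^0$ is bounded by an absolute constant for large $\beta$. This follows from Proposition \ref{gauss}(a), since the same is true of $f_b$ in the spin model.

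In both models, replacing $\phi$ by its averages on blocks of side $\ell$ changes $\pi\xi_b$ by $O(N^{-1/2})$ in $L^2$. After this replacement, the Gaussian conditional expectation of $f_b^0-a(\pi\xi_b)$ is a Lipschitz function of the normalized block averages of $h$, the harmonic extension of $\phi$ to $D=2B$. By Proposition \ref{gauss}(a),(b), $Y$ is therefore approximated in law by
$$
Y^0=\Lambda^{-3/2}\,\E_B\sum_{b\subset B}\bigl(f^0_b-a(\pi\xi_b)\bigr),\quad\text{computed in the Gaussian model.}
$$

\emph{Step 3: the Gaussian estimate.} After integration of the observation noise, $f_b^0$ is a function of $\nabla\phi$ in $8b$. Write its Wiener chaos expansion as $a_0+l_b(\phi)+\sum_{j\ge2}f_{b,j}$. Define the linear map $a_1$ by requiring $a_1(\pi\xi_b)=l_b(\phi)$ whenever $\phi$ is affine on $8b$, and let $a=a_0+a_1$. The law of $\nabla\phi$ has all the lattice and $G_*$ symmetries, so $a$ is independent of $b$ and has the required symmetries.

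If $l$ is a linear function of $\nabla\phi$ in $8b$, a cut-off argument gives
$$|l(u)|\le C\|l\|_{L^2}\|\nabla u\|_{\ell^2(16b)}\quad\text{for every function }u.$$
In particular $a_1$ is bounded. The $L^2$ norm of $\E_Bl$ is at most the supremum of $C|l(u)|$ over functions $u$ harmonic in $2B$ with $\|\nabla u\|\le1$. These satisfy $|\nabla u|\le C(\Lambda r)^{-3/2}$ and $|\nabla^2u|\le C(\Lambda r)^{-5/2}$ on $16b$. Hence $\E_B$ reduces the norm of $l$ by a factor $C\Lambda^{-3/2}$, and by a factor $C\Lambda^{-5/2}$ if $l$ vanishes on affine functions.

It follows that $\E_B$ reduces the norm of $f_{b,j}$ by $(C\Lambda^{-3/2})^j$. On the $j$th chaos the $L^q$ norm is at most $q^{j/2}$ times the $L^2$ norm \cite{J}. For $q\le c\Lambda^3$ we obtain
$$
\|Y^0\|_{L^q}\le C\Lambda^{3/2}\bigl(\sqrt q\,\Lambda^{-5/2}+q\Lambda^{-3}\bigr)\le Cq/\Lambda .
$$
For large $\Lambda$ this is at most $q/8$, and $q_0\le c\Lambda^3$.
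\end{proof}

We fix a large $\Lambda$ and set $\mathcal R=\{r_0\Lambda^j:j\ge0\}$.

\begin{proposition}\label{constants}
For every large $\beta$ there are $s\le1$ and $\kappa$, both equal to $1+O(\beta^{-1/2})$, such that
$$
\dist(Q_b,\cN_s)\qquad\text{and}\qquad\max_{|X|\le1}\Bigl|\E_b\Bigl(r^{-3/2}J(c^{b,i}X)-\kappa\,(X\cdot Q_b):\xi_{b,i}\Bigr)\Bigr|
$$
tend to zero in $\|\cdot\|_{\exp}$ as $r\to\infty$ in $\mathcal R$, uniformly over the measures $\mu_R$ with $R\ge8r$.
\end{proposition}
\begin{proof}
By symmetry take $i=1$. Let $F_b\in\so^*$ be the conditional expectation in the statement, with $\kappa$ replaced by a number $\kappa_r$, and let $\delta_r=\|F\|_{(r)}$. Start with $\kappa_{r_0}=1$. Since $(X\cdot Q_x):Q_x=0$, the expression inside $\E_b$ is then a combination of the products $\sqrt\beta\,(X\cdot(Q_x-Q_b)):(Q_y-Q_x)$. So $\delta_{r_0}\le C\beta^{-1/2}$.

Apply Lemma \ref{contraction}, rescaled by $\delta_r$. The observable is odd under the reflection in direction $1$ and even under the other two. Hence $a$ is linear and depends only on $\xi_{b,1}$. The $G_*$-equivariant maps $T\to\so^*$ form a line, so $a[P](\xi)(X)=\lambda(X\cdot P):\xi_1$ with $|\lambda|\le C\delta_r$. Set $\kappa_{\Lambda r}=\kappa_r+\lambda$. The new observable differs from $Y_B$ by the conditional expectation of
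$$
\kappa_r\Lambda^{-3/2}\sum_b\bigl(X\cdot(Q_b-Q_B)\bigr):\xi_{b,1}+\lambda\bigl(X\cdot(\Pi Q_B-Q_B)\bigr):\xi_{B,1}.
$$
These are products of sub-Gaussian variables. Therefore
$$
\delta_{\Lambda r}\le\bigl(\tfrac14+C\beta^{-1/2}\bigr)\delta_r+C|\kappa_r|(\beta r)^{-1/2},\qquad|\kappa_{\Lambda r}-\kappa_r|\le C\delta_r .
$$
Thus $\delta_r\to0$ geometrically, and $\kappa_r\to\kappa=1+O(\beta^{-1/2})$.

Next take $F_b=\E_b(Q_b-f_r(\Pi Q_b))$, where $f_r(\lambda P)=\lambda(s_rP+s_r'I)$ for $P\in\cN$. Start with $s_{r_0}=1$ and $s'_{r_0}=0$. The constant term of $a$ is fixed by $G_*$, so its extension has the same form as $f_r$. Add it to $f_r$ to define $f_{\Lambda r}$. Averages carry the factor $\Lambda^{-3}$, and we get
$$\delta_{\Lambda r}\le C\Lambda^{-3/2}\delta_r+C(|s_r|+|s_r'|)(\beta r)^{-1/2},$$
with the first $C$ independent of $\Lambda$. Again $\delta_r\to0$ and the coefficients converge. The operator $\E_b$ can be dropped, because $Q_b-f_r(\Pi Q_b)$ differs by $O((\beta r)^{-1/2})$ from the same expression for a cube outside $2b$. Finally, $b$ is ordered except with probability $e^{-c\beta r}$, and $Q_b\in K$. This forces $s'=(1-s)/3$ and $s\le1$.
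\end{proof}

\emph{From now on $\beta$ is fixed.} Constants may depend on it, and $o(1)$ refers to large volumes.

\begin{proposition}\label{CLT}
Let $\vartheta_1,\dots,\vartheta_k$ be smooth functions on $\Om$. Set $\theta_j=R^{-1/2}\vartheta_j(\cdot/R)$ and $\zeta_j=\sqrt\beta\,\nabla Q(\nabla\theta_j)$. In every limit law of $(Q_\T,\zeta_1,\dots,\zeta_k)$ under $\mu_R$ as $R\to\infty$, we have $Q_\T=P^s$ with $P\in\cN$. Given $P$, the vectors $\pi_P\zeta_j$ are centered Gaussian, with covariance $\kappa^{-1}\int_\Om\nabla\vartheta_j\cdot\nabla\vartheta_l\,dx$ times the identity of the tangent plane.
\end{proposition}
\begin{proof}
The first assertion follows from Proposition \ref{constants} and \eqref{GD2}. Let $G=g(Q_\T)\exp(i\sum v_j:\zeta_j)$, with $g$ smooth and $v_j\in\M$. Tile the torus by blocks $b$ of side $r=\eta R\in\mathcal R$, with $\eta$ small and, along a subsequence, fixed. Up to $O(\eta)+o(1)$ in $L^2$, the difference
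$$J(\nabla\theta_l\,X)-\kappa(X\cdot Q_\T):\zeta_l$$
is a sum of $3\eta^{-3}$ terms. Each is $O(\eta^{3/2})$ times a variable $A_b$ of the type inside $\E_b$ in Proposition \ref{constants}.

We have $\zeta_j=\sqrt\beta\sum(-\Delta\theta_j)_xQ_x$ and $|\Delta\theta_j|\le CR^{-5/2}$. By \eqref{GD2}, $\|G-\E_bG\|_{L^2}\le C\eta^{5/2}+o(1)$. Since $A_b$ is bounded in $L^2$ and $\E_bA_b\to0$, we get $|\mu(A_bG)|\le C\eta^{5/2}+o(1)$. The total error is $O(\eta)+o(1)$.

Now use \eqref{Ward}, and let $R\to\infty$ and then $\eta\to0$. In the limit law
$$
\kappa\,\E\bigl[(X\cdot P^s):\zeta_l\ G\bigr]=i\sum_j\int_\Om\nabla\vartheta_j\cdot\nabla\vartheta_l\,dx\ \E\bigl[(X\cdot P^s):v_j\ G\bigr].
$$
As $g$ and $X$ are arbitrary, this is the differential equation of the stated conditional characteristic function.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
\subsection{Compactness and lower bound}
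\begin{proof}[Proof of Theorem {\rm\ref{main}(i)}]
Let $M\ge2$, and choose $r\in\mathcal R$ with $M\le rL^{-2/3}\le\Lambda M$. The torus contains $n\le L/M^3$ blocks $b$ of side $r$. Define $\xi_b^\circ$ like $\xi_b$, using only the edges contained in $b$. Let $\pi_b=\pi_{\Pi Q_b}$ if $b$ is ordered and $\pi_b=0$ otherwise. Consider the invariant function
$$
G_b=\min\Bigl\{\frac\kappa2|\pi_b\xi_b^\circ|^2,\ M^4\Bigr\}.
$$
On the torus of side $2r$, the $24$ edge functions defining the $\xi^\circ_{b,i}$ are orthogonal and have norm at most $1$. By Fourier truncation, their projections onto gradients can be approximated by the gradients in Proposition \ref{CLT}. So the $48$ components of the $\pi_b\xi^\circ_b$ are asymptotically Gaussian given $P$, with covariance at most $\kappa^{-1}$. For large $L$ it follows that
$$\mu_{2r}\Bigl(\exp\Bigl((1-1/M)\sum_bG_b\Bigr)\Bigr)\le2M^{24}.$$
Proposition \ref{product}(b), applied to $\exp((1-1/M)G_b-M^4)$, bounds the corresponding mean under $\mu_L$ by $(CM^7)^n$. We let $M\to\infty$ sufficiently slowly with $L$. Then for every $a>0$
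\begin{equation}\label{sharp}
\mu_L\Bigl(\sum_bG_b\ge aL\Bigr)\le e^{-aL+o(L)} .
\end{equation}

Let $\bar Q_\e$ and $g_\e$ be equal on $\e b$ to $Q_b$ and to $\beta^{-1/2}Lr^{-3/2}\xi^\circ_b$, respectively. Given $A$, there are events $\mathcal G_L$ with $\mu_L(\mathcal G_L^c)\le e^{-cAL+o(L)}$ on which, uniformly,
\begin{gather*}
\sum_b|\xi^\circ_b|^2+\beta r\sum_{b\sim b'}|Q_b-Q_{b'}|^2\le AL,\\
\int_\Om\dist(\bar Q_\e,\cN_s)\,dx\to0,\qquad g_\e-\nabla Q_\e\to0\ \text{ in distributions}.
\end{gather*}
The first property follows as in Lemma \ref{basic}(b). For the second, Propositions \ref{constants} and \ref{product}(c) show that the integral exceeds $\eta$ with probability at most $\exp(Cn-c\eta n/\delta_r)$, where $\delta_r\to0$. This is superexponentially small in $L$ if $M$ grows slowly. For the third, testing against a smooth function gives $L^{-2}\nabla Q(c)$ with $\|c\|^2=o(L^3)$. We use \eqref{GD} and a diagonal argument over a countable dense set of test functions.

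Consider any sequence of configurations in $\mathcal G_L$ with $Q_\e\in\mathcal C$. By the discrete Rellich theorem, along a subsequence $\bar Q_\e\to Q$ strongly in $L^2$, with $Q\in\mathcal C\cap W^{1,2}(\Om;\cN_s)$. Moreover $g_\e\rightharpoonup\nabla Q$ in $L^2$. The projections $\pi_b$ converge in measure to the tangent projection at $Q$, which fixes $\nabla Q$. The truncation in $G_b$ is inactive where $|g_\e|^2\le cM$, hence outside a set of vanishing measure. By weak lower semicontinuity,
$$
\liminf\frac1L\sum_bG_b\ge\frac{\beta\kappa}2\int_\Om|\nabla Q|^2dx\ge\beta\inf_{\mathcal C}F .
$$
We conclude by \eqref{sharp}, letting $A\to\infty$.
\end{proof}

\subsection{Recovery measures in the presence of defects}
Maps that are smooth outside a finite set are dense in $W^{1,2}(\Om;\cN)$ \cite{Be,HL}. Near each singular point we may replace such a map by the homogeneous extension of its values on a suitable small sphere. It therefore suffices to consider maps $P:\Om\to\cN$ that are locally Lipschitz outside a finite set $\Sigma\ne\emptyset$, are of class $C^1$ outside a closed null set, and satisfy $|\nabla P|\le C/\dist(\cdot,\Sigma)$. We fix such a map. Constants may now depend on it.

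Set $P_x=P(\e x)$, with any value on $\Sigma$, and $d_x=\max\{1,\dist(x,L\Sigma)\}$. Let $O_{xy}=e^{a_{xy}}$ be a rotation of least angle with $O_{xy}\cdot P_y=P_x$, so that $|a_{xy}|\le C/d_x$. Define
$$
H^O=\frac\beta2\sum_{xy}|Q_x-O_{xy}\cdot Q_y|^2 .
$$
A \emph{parallel frame} at $x$ is obtained by choosing $g_x$ with $g_x\cdot Q_*=P_x$ and transporting it by $O$ along paths that follow the three coordinate directions in order. In the variables $g_y^{-1}\cdot Q_y$, the field $P$ becomes $Q_*$, and each $O_{yy'}$ becomes a rotation about $e_3$ by an angle $\alpha_{yy'}$. The holonomy of a plaquette is the area enclosed by its image in $S^2$. Hence, for large $d_x$,
\begin{equation}\label{holonomy}
|\alpha|\le C\rho/d_x^2\quad\text{within distance $\rho\le d_x/10$ of }x .
\end{equation}
In general there is no global frame with small angles. The next proposition shows that $H^O$ nevertheless has no extra free energy at order $L$.

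Let $\ell_0\asymp L^{1/100}$ and $\ell_1\asymp L^{7/10}$ be powers of two. We write $\cS(\nu)=-\nu(\log(d\nu/dQ))$ for the entropy.

\begin{proposition}\label{twisted}
There are probability measures $\nu=\nu_L$ such that
$$\cS(\nu)-\nu(H^O)\ge\log Z_L-o(L).$$
Moreover, if $d_x\ge2\ell_1^{4/3}$, the marginal of $\nu$ on the ball of radius $10\ell_1$ about $x$, read in a parallel frame, is within $o(1)$ of that of $\mu_L^{\ell_1}$, uniformly in $x$.
\end{proposition}
\begin{proof}
Let $n=\lceil\log^2L\rceil$. We call a quantity \emph{negligible} if it is $O(L^{-j})$ for every $j$. All log-densities below are bounded by a power of $L$. So a negligible change in total variation causes a negligible change in entropy, and a negligible $\cI$ gives a negligible conditional mutual information.

Let $x_B$ be the lowest corner of the block $B$, and let $Q_B^O$ be the average of its spins after transport to $x_B$ along coordinate paths. We use the Hamiltonians
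\begin{equation}\label{Ham}
H^O+\frac12\sum_Bt_B|y^O_B|^2,\qquad y_B^O=\sqrt{\beta\ell_B}\,(\Pi Q_B^O-P_{x_B}),
\end{equation}
whose form is preserved by changes of frame.

\emph{Step 1: local models.} A \emph{local model} of scale $\tau\in[\ell_0,\ell_1]$ is the Gibbs measure, on the torus of side $L$, of a Hamiltonian \eqref{Ham} of the following kind. The field $P$ equals $Q_*$, and $O$ consists of rotations about $e_3$ by angles $\alpha$. Both $\alpha$ and $t_B-t_B(\tau)$ vanish outside a ball of radius $Cn^{10}\tau$, and
$$\tau^{3/2}|\alpha|+|t_B-t_B(\tau)|\le\delta\le L^{-c}.$$
Its cells have side $m\ell(\tau)$.

This Hamiltonian differs from that of $\mu^\tau$ by $O(n^{30})$ terms, one for each cell. Each term is a current $J(c)$ with $\|c\|\le C\delta$, plus an error bounded by $C\delta(1+\sum|y_B|^2)$, the sum being over boundedly many blocks. By Lemmas \ref{basic}(c) and \ref{density} and Proposition \ref{product}(a), each term has $\|\cdot\|_{\exp}\le C\delta$ under $\mu^\tau$. Therefore
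\begin{equation}\label{L2}
\text{the density of a local model with respect to $\mu_L^\tau$ is $1+O(n^{30}\delta)$ in }L^2 .
\end{equation}
For the same reason, the conditional laws in Lemma \ref{perc} change by at most $\eta/2$, outside local events of probability $o(1)$. By the choice of $\delta_0$, \eqref{L2} and the Cauchy--Schwarz inequality, that lemma applies. We obtain:

\smallskip
(M) \emph{In a local model, the left-hand side of \eqref{mixing} is negligible.}
\smallskip

We also need the following consistency property.

\smallskip
(C) \emph{If two local models represent the same Hamiltonian within $n$ cells of a ball $A$, possibly in different frames, then their laws on $A$ differ negligibly.}
\smallskip

Indeed, the frames differ by a constant element of $G_*$ and by rotations about $e_3$ whose angles have gradient $O(\delta\tau^{-3/2})$. Extending these angles with a cut-off, we reduce to equal frames. We then join the two models by a path of local models that keeps the terms near $A$ fixed. The derivative of the probability of an event in $A$ is its covariance with a polynomially bounded function of distant spins. This is negligible by (M) and \eqref{chain}.

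\emph{Step 2: a local free energy.} Set
$$\tau_x=\min\{\ell_1,\max\{\ell_0,d_x^{3/4}\}\}.$$
For $\lambda\in[\ell_0,\ell_1]$ let $\mathcal H_\lambda$ be \eqref{Ham} with $t_B=t_B(\min\{\lambda,\tau_{x_B}\})$. Partition the torus into blocks, called \emph{tiles}, such that the tile containing $x$ has side between $8m\tau_x$ and $Cm\tau_x$. The \emph{core} is the union of the tiles that meet $\{d_x<\ell_0^{4/3}/2\}$. It has $O(\ell_0^4)$ sites.

Let $x$ lie outside the core and let $\tau=\min\{\lambda,\tau_x\}$. Within distance $n^{10}\tau$ of $x$, the function $\tau_y$ has relative variation at most $Cn^{10}\tau^{-1/3}$. By \eqref{holonomy}, in the same region
$$\tau^{3/2}|\alpha|\le Cn^{10}\tau^{5/2}d_x^{-2}\le Cn^{10}\tau^{-1/6}.$$
Thus $\mathcal H_\lambda$ is represented there by a local model of scale $\tau$.

Color the tiles with $O(n^3)$ colors, so that tiles within $2n$ tile-lengths of each other have different colors. Order the sites by color, then by tile, and inside each tile so that every block is an interval. Put the core last. Assign each term of the Hamiltonian to its lowest corner, and let $h_x$ be the sum of the terms assigned to $x$. Define
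\begin{equation}\label{localF}
\cF(\lambda)=\sum_{x\notin\,{\rm core}}\Bigl(\cS\bigl(Q_x\,\big|\,Q_y:\ y<x,\ |y-x|\le4nm\min\{\lambda,\tau_x\}\bigr)-\E h_x\Bigr).
\end{equation}
Here the conditional entropy and the mean are computed in a local model of $\mathcal H_\lambda$ at $x$.

By (C), the choice of local model has a negligible effect. Near $x$, the earlier sites form a union of cells together with a part of the cell of $x$. By (M), conditioning on further earlier sites also has a negligible effect. In particular, take a single local model and any order in which its cells are intervals. By the chain rule for entropy,
\begin{equation}\label{exact}
\text{the sum in \eqref{localF}, taken over all sites, is its $\log Z$ up to a negligible error.}
\end{equation}

\emph{Step 3: construction of $\nu$.} Sample the tiles outside the core in order. For each tile use its conditional law, in a local model of $\mathcal H_{\ell_1}$, given the earlier tiles within $n$ tile-lengths. Call those tiles its parents. Sample the core uniformly and independently.

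Colors decrease from a tile to its parents, so all ancestors of a tile lie within $O(n^4)$ tile-lengths. Fix $x$ outside the core. Consider the non-core tiles within $2n$ tile-lengths of $x$, together with their ancestors. We claim that their joint law under $\nu$ differs negligibly from that in the local model at $x$. In that model, by (M), the law of one of these tiles given the earlier ones is close to its law given its parents. By (C), the latter is close in mean to the kernel used for $\nu$. The claim follows by induction along the order.

With \eqref{L2} this proves the assertion on marginals. The entropy of $\nu$ is exactly the sum of the mean entropies of its kernels. The claim and (M) therefore give
$$
\cS(\nu)-\nu(H^O)\ge\cS(\nu)-\nu(\mathcal H_{\ell_1})=\cF(\ell_1)+O(\ell_0^4).
$$

\emph{Step 4: the value of $\cF(\ell_0)$.} In the local model at $x$, multiply $\alpha$ by $t\in[-1,1]$. The corresponding term of \eqref{localF} is even in $t$, because the half-turn about $e_1$ belongs to $G_*$ and reverses the angles. The first two derivatives of the Hamiltonian in $t$ are bounded by $n^C\ell_0^4d_x^{-2}$ and by its square. The log-densities of the marginals involved, and $h_x$, are bounded by $n^C\ell_0^3$. So the term differs from its value at $t=0$ by at most $C\ell_0^{12}d_x^{-4}$. Summing over $x$ and using \eqref{exact} for $\mu^{\ell_0}$, we get
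$$\cF(\ell_0)=\log Z_L^{\ell_0}+O(\ell_0^{12}).$$

\emph{Step 5: the value of $\cF(\ell_1)$.} Pass from $\mathcal H_{\ell_0}$ to $\mathcal H_{\ell_1}$ along $\mathcal H_\lambda$, changing one coefficient $t_B$ at a time by amounts at most $L^{-10}$. Only blocks with $\tau_{x_B}>\lambda$ are involved, and these are far from the core.

Consider one such change. By (C), the terms of \eqref{localF} at distance more than $n^2\lambda$ from $B$ change negligibly, and the others can all be computed in one local model at $x_B$. The same is true of the sum \eqref{exact} for that model, with an order that agrees with ours near $B$. Hence $\cF$ changes by the same amount as the logarithm of the partition function of that model, up to a negligible error. Summing polynomially many changes gives
$$
\cF(\ell_1)-\cF(\ell_0)=-\frac12\int_{\ell_0}^{\ell_1}\sum_{B:\,\tau_{x_B}>\lambda}t'_B(\lambda)\,\E_{\lambda,B}|y_B^O|^2\,d\lambda+o(1),
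$$
where $\E_{\lambda,B}$ refers to a local model of $\mathcal H_\lambda$ at $x_B$.

Compare this with \eqref{dlogZ}. Only blocks with $\ell_B\asymp\lambda$ contribute, and $|t_B'|\le C/\lambda$. There are $O(\lambda)$ such blocks with $d_{x_B}<2\lambda^{4/3}$, and their means are bounded in both formulas. For the other blocks the local model has homogeneous coefficients. By \eqref{L2} and \eqref{holonomy}, the two means then differ by at most $Cn^{40}\lambda^{5/2}d_{x_B}^{-2}$. The sum of these differences is at most $Cn^{40}\lambda^{-1/2}L$. Thus
$$
\cF(\ell_1)=\log Z_L^{\ell_1}+O\bigl(\ell_0^{12}+\ell_1+n^{40}\ell_0^{-1/2}L\bigr)=\log Z_L^{\ell_1}+o(L).
$$
Finally, Lemma \ref{density} gives $\log Z_L^{\ell_1}\ge\log Z_L-C(L/\ell_1)^3-C\log L$, and $(L/\ell_1)^3=o(L)$.
\end{proof}

\subsection{Upper bound}
It remains to remove the rotations $O_{xy}$ from the Hamiltonian at the optimal cost.

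\begin{proof}[Proof of Theorem {\rm\ref{main}(ii)}]
Let $P$ be as above, with $P^s\in\mathcal O$. It suffices to argue along a subsequence of any given sequence of values of $L$.

\emph{Step 1: a uniform state.} We may assume that the averages of $\mu_L^{\ell_1}$ over translations converge locally to a measure $\mu_*$. It is invariant under $G_*$ and under the symmetries of $\Z^3$. The effect of the pinning on finitely many spins vanishes uniformly. Hence $\mu_*$ is a Gibbs measure for $H$, and satisfies \eqref{Ward} for finitely supported $\theta$.

By Proposition \ref{product}(a) and Lemma \ref{density}, tail bounds for invariant functions on cubes of side at most $4\ell_1$ pass from $\mu$ to $\mu_L^{\ell_1}$. Thus the sub-Gaussian bounds for $J$ and $\nabla Q$, and Proposition \ref{constants}, hold for $\mu_*$. Comparing a cube $b$ of side $r$ with a nearby pinned block also gives $\mu_*(|\Pi Q_b-Q_*|)\le Cr^{-1/2}$. Therefore
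\begin{equation}\label{LLN}
\mu_*(|Q_b-Q_*^s|)\to0\quad\text{as $r\to\infty$ in }\mathcal R,\qquad\mu_*(Q_0)=Q_*^s .
\end{equation}

\emph{Step 2: a cell formula.} Let $B$ be a cube of side $w\in\mathcal R$, and let $B^\circ$ be the set of sites all of whose neighbors lie in $B$. For $a=(a_1,a_2,a_3)\in T^3$, regarded as generators, set
$$
Z_B(a)=\int\exp\Bigl(-\frac\beta2\sum_i\sum_{x,x+e_i\in B}|Q_x-e^{a_i}\cdot Q_{x+e_i}|^2\Bigr)d\omega_{B^\circ}.
$$
By the symmetries of $\mu_*$, there is a number $\lambda_w$ such that
\begin{equation}\label{cell}
-\frac{d^2}{dt^2}\mu_*\bigl(\log Z_B(ta)\bigr)\Big|_{t=0}=\lambda_ww^3\sum_i|a_i\cdot Q_*|^2 .
\end{equation}
We claim that $\lambda_w\to\beta\kappa s^2$.

Take $a=(X,0,0)$. Let $c$ be the indicator of the edges of direction $1$ in $B$. Let $\theta$ be finitely supported, equal to $x_1$ plus a constant on $B$, with $\|\nabla\theta\|\le Cw^{3/2}$. Then $Z_B(ta)$ is $Z_B(0)$ evaluated at the spins $e^{t\theta X}\cdot Q$. With $j=\E[J(cX)|\omega_{(B^\circ)^c}]$, the left-hand side of \eqref{cell} is
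$$\beta\mu_*(\partial_{\theta X}j)=\beta\mu_*\bigl(J(\nabla\theta\,X)\,j\bigr).$$
Divide $B$ into cubes $b$ of side $\eta w\in\mathcal R$. Apply Proposition \ref{constants} and \eqref{LLN} to those with $2b\subset B^\circ$. The remaining edges contribute $O(\eta^{1/2}w^{3/2})$ in $L^2$. Note that $\nabla Q(c)$ does not depend on $\omega_{B^\circ}$. Letting $w\to\infty$ and then $\eta\to0$, we obtain
$$
j=\kappa\sqrt\beta\,(X\cdot Q_*^s):\nabla Q(c)+o(w^{3/2})\quad\text{in }L^2(\mu_*).
$$
A second use of \eqref{Ward}, with \eqref{LLN}, gives
$$\mu_*\bigl(J(\nabla\theta\,X)\,j\bigr)=\kappa|X\cdot Q_*^s|^2w^3+o(w^3).$$
This proves the claim.

\emph{Step 3: the recovery measure.} Let $H_t$ be $H^O$ with $O_{xy}$ replaced by $e^{ta_{xy}}O_{xy}$, so that $H_0=H^O$ and $H_{-1}=H$. Let $\sigma$ rotate each spin $Q_x$ by a half-turn about the director of $P_x$. The axis of $O_{xy}$ is orthogonal to the directors at $x$ and $y$, and hence $H_t\circ\sigma=H_{-t}$. In a parallel frame $\sigma$ is an element of $G_*$. By concavity of the entropy, we may therefore take the measure $\nu$ of Proposition \ref{twisted} to be $\sigma$-invariant.

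Tile the torus by cubes $B$ of side $w$. Let $D=\bigcup B^\circ$ and
$$\Psi(t)=\log\int e^{-H_t}d\omega_D .$$
Define $\nu'$ by sampling $\omega_{D^c}$ from $\nu$, and then $\omega_D$ from its conditional law under $\mu_L$. By the Gibbs variational principle in $D$ and Proposition \ref{twisted}, its relative entropy satisfies
$$
{\rm Ent}(\nu'|\mu_L)=\log Z_L-\cS(\nu')+\nu'(H)\le\nu\bigl(\Psi(0)-\Psi(-1)\bigr)+o(L).
$$
By symmetry $\nu(\Psi'(0))=0$. Also $|\Psi'''|\le C_w\sum_xd_x^{-3}=O(\log L)$. The right-hand side is thus $-\frac12\nu(\Psi''(0))+o(L)$.

The edges joining different cubes contribute at most $CL/w+o(L)$ to $\Psi''(0)$. A cube near $x$ contributes at most $C_wd_x^{-2}$, so we may discard a small neighborhood of the set where $P$ is not $C^1$. Elsewhere we use parallel frames on balls of radius $10\ell_1=o(L)$. There the angles $\alpha$ tend to zero, $La_{x,x+e_i}$ is asymptotically constant, and $La_{x,x+e_i}\cdot P_x=-\partial_iP+o(1)$. Average over the $w^3$ positions of the tiling, and use Proposition \ref{twisted} and \eqref{cell}. For at least one position,
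$$
{\rm Ent}(\nu'|\mu_L)\le L\Bigl(\frac{\lambda_w}2\int_\Om|\nabla P|^2dx+\frac Cw+o(1)\Bigr).
$$

In the same frames, the resampling kernel of each cube is within $o(1)$ of the conditional law under $\mu_L^{\ell_1}$. So $\nu'$ and $\nu$ have asymptotically the same marginals on cubes of fixed size. By \eqref{LLN}, the average of $\nu'(|Q_b-P_{x_b}^s|)$ over all cubes $b$ of side $r$ tends to zero as $L\to\infty$ and then $r\to\infty$. Hence $Q_\e\to P^s$ weakly$^*$ in $\nu'$-probability, and $\nu'(Q_\e\in\mathcal O)\to1$.

The entropy inequality reads
$$-\nu'(Q_\e\in\mathcal O)\log\mu_L(Q_\e\in\mathcal O)\le{\rm Ent}(\nu'|\mu_L)+\log2 .$$
Letting $L\to\infty$ and then $w\to\infty$, we obtain
$$
\limsup_{\e\to0}\Bigl(-\frac\e\beta\log\mu_L(Q_\e\in\mathcal O)\Bigr)\le\frac{\kappa s^2}2\int_\Om|\nabla P|^2dx=F(P^s).
$$
The conclusion follows from the density of such maps $P$.
\end{proof}

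\end{document}
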